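\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\OO{{\mathcal O}}
\def\PP{{\mathbb P}}
\def\KK{{\mathbb K}}
\def\BB{{\mathcal B}}
\def\Aut{\mathop{\rm Aut}\nolimits}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\centerline{\Large\bf Uniform Restriction Theorems for Principal Bundles}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p\ge0$. Let $X$ be a smooth projective variety of dimension $n\ge2$ with a very ample line bundle $H$, and put $\kappa=\max\{0,\mu_{\max}(\Omega_X)\}/H^n$. We show that every semistable (resp. stable) principal $G$-bundle on $X$ remains semistable (resp. stable) on a general complete intersection curve whose degrees are at least $c(G)(1+\kappa)$. The constant $c(G)$ is explicit and depends only on the root system. In particular the bound is independent of the bundle. If $p=0$, or $p$ is at least twice the Coxeter number minus one, or the bundle is strongly semistable, the term $\kappa$ can be dropped. In general the linear growth in $\kappa$ is optimal: it occurs for $SO_8$ in characteristic two.
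\end{abstract}

2020 Mathematics Subject Classification: 14J60, 14D06, 14G17

Key words: principal bundle, restriction theorem, canonical reduction, Frobenius morphism

\section{Introduction}

Mehta and Ramanathan \cite{MR1,MR2} proved that a semistable (resp. stable) sheaf on a polarised variety stays semistable (resp. stable) on general complete intersection curves of high degree. Biswas and G\'omez \cite{BG} proved restriction theorems for principal bundles over $\mathbb C$, and Gurjar \cite{Gu} treated all reductive groups in all characteristics. The degrees in \cite{Gu} depend on the bundle, and no estimate for them is given.

For semistable sheaves in characteristic zero, Flenner \cite{Fl} gave a bound which involves only the rank, $n$ and $H^n$. The bounds of Langer \cite{La1,La3} apply in positive characteristic, but they grow with the discriminant of the sheaf. The paper \cite{La3} also contains a restriction theorem for strong semistability when $\mu_{\max}(\Omega_X)\le0$.

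Our purpose is to remove the dependence on the bundle from both theorems of \cite{Gu}, and to find how the degrees must depend on the variety. Let $b$ be the number of positive roots of $G$, and let $h$ be the largest Coxeter number of a simple factor. In section 2 we define an integer $\nu\le b$. It equals $\lfloor r^2/4\rfloor$ for $GL_r$. Let $d_0$ be the least positive integer with
\begin{equation}\label{d0}
\binom{d_0+n-1}{n-1}\ \ge\ \nu+n .
\end{equation}
Thus $d_0\le\nu+1$ for all $n$. We prove the following about general complete intersection curves.

\begin{itemize}
\item In every characteristic, semistability and stability are preserved once all the degrees are at least $c(G)(1+\kappa)$ (Theorems \ref{ss} and \ref{st}).
\item If $p=0$, or $p\ge2h-1$, or the bundle is strongly semistable, then degrees $\ge d_0$ preserve semistability and degrees $\ge(2b+3)d_0$ preserve stability (Theorems \ref{good} and \ref{st}).
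\item For $p=2$ there are surfaces with arbitrarily large $\kappa$ which carry a stable $SO_8$-bundle that is not semistable on any smooth curve in $|dH|$ with $d<2\kappa$ (Proposition \ref{ex}). So a bound depending only on $G$ does not exist in general.
\end{itemize}

We do not determine the optimal dependence on $G$; see Remark \ref{rank}.

Several ideas in the proofs are borrowed. Differentiating the canonical reduction along the family of curves is the Grauert--M\"ulich method used in \cite{Fl}, and its combination with descent under the relative Frobenius morphism is taken from \cite{La3}. There the resulting estimate gets worse with the order of the descent. Our main step, Proposition \ref{syz}, is an estimate independent of that order. It uses Hirschowitz's degeneration of a cycle to a Borel-invariant cycle \cite{Hi}. Degeneration to reducible hypersurfaces comes from \cite{MR1,Gu}, and Lemma \ref{centre} is a variant of Kempf's construction \cite{Ke}. The quadratic form in our example was used on curves by Pauly \cite{Pa}.

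Section 2 fixes the notation and contains three preparatory lemmas.

Section 3 contains the two degeneration arguments.

Section 4 treats semistable bundles and section 5 treats stable bundles.

Section 6 gives the examples which limit the possible bounds.

\section{Preliminaries}

Throughout, $X$ is a smooth projective variety of dimension $n\ge2$ over $k=\bar k$, embedded in $\PP^N$ by $H$. Degrees and slopes on all subvarieties are taken with respect to $H$. If $p>0$, then $F$ is the absolute Frobenius morphism, and a bundle is {\it strongly} (semi)stable if all its Frobenius pull-backs are (semi)stable.

Let $E$ be a principal $G$-bundle on $X$. Its (semi)stability depends only on the flag bundles $E/P$, so in the proofs we may assume that $G$ is adjoint and non-trivial. Fix a maximal torus $T$ and a Borel subgroup containing it. We identify real characters and real cocharacters of $T$ by a Weyl invariant scalar product.

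Let $P$ be a standard parabolic, $\mathfrak u_P$ the Lie algebra of its unipotent radical, and $T_P$ the relative tangent bundle of $E/P\to X$. A {\it reduction} $\sigma$ to $P$ on a smooth subvariety $Y$ is a rational section of $E/P$ over $Y$. It is defined outside codimension two, and we put
$$\deg\sigma=-\deg\sigma^*T_P .$$
Then $E|_Y$ is semistable (resp. stable) if and only if $\deg\sigma\le0$ (resp. $<0$) for all reductions to maximal parabolics. Put $V_P=\bigwedge^{\dim\mathfrak u_P}\mathfrak g$. The line $\det\mathfrak u_P\subset V_P$ attaches to $\sigma$ a saturated rank one subsheaf $\ell_\sigma\subset E(V_P)|_Y$ of degree $\deg\sigma$. Let $w$ be the maximum of $\dim V_P$ over the maximal parabolics. Note that $w\ge3$.

Group the roots of $\mathfrak g/\mathfrak p$ according to their coefficients at the simple roots which are not roots of the Levi quotient $L$ of $P$. This gives a $P$-stable filtration of $\mathfrak g/\mathfrak p$. Its quotients $U_\beta$ are $L$-modules on which the centre of $L$ acts by a character. We define $\nu$ to be the largest dimension of a $U_\beta$, over all $P$. A reduction $\sigma$ gives bundles $U_\beta(\sigma)$, which are the graded pieces of $\sigma^*T_P$.

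We shall use the following known results.

\begin{proposition}\label{known}
Let $E$ be a $G$-bundle on a smooth projective curve over an algebraically closed field.

(i) {\rm(\cite{Be})} There is a unique reduction $(P,\sigma)$, the canonical one, whose Levi bundle is semistable and whose type $\mu$ is positive on the simple roots not belonging to $L$. Here $\mu$ is the rational cocharacter, central in $L$, such that $\langle\chi,\mu\rangle$ is the degree of the line bundle defined by $\sigma$ and $\chi$, for every character $\chi$ of $P$.

(ii) {\rm(\cite[Theorem 5.1]{La2})} If $p>0$, then for some $j$ the canonical reduction of $F^{j*}E$ has strongly semistable Levi bundle.

(iii) Let $U$ be an $L$-module on which the connected centre acts by a character. The vector bundle associated to $U$ and a semistable $L$-bundle is semistable if $p=0$ {\rm(\cite{RR})}. The same holds if $\langle\omega,2\rho_L^\vee\rangle<p$ for all weights $\omega$ of $U$, where $2\rho_L^\vee$ is the sum of the positive coroots of $L$ {\rm(\cite[Theorem 3.1]{IMP})}. The vector bundle is strongly semistable if the $L$-bundle is so {\rm(\cite[Theorem 3.23]{RR})}.
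\end{proposition}

For the canonical reduction, the bundle in (iii) has slope $\langle\omega,\mu\rangle$. In particular each $U_\beta(\sigma)$ has negative degree. The Frobenius pull-backs of the reduction in (ii) are again canonical.

\bigskip
\centerline{\bf Generic complete intersections}
\medskip

Fix an algebraically closed field $\KK$ of infinite transcendence degree over $k$. The subfields which we consider have finite transcendence degree over $k$. A complete intersection in $X_\KK$, cut out by forms $f_1,\dots,f_r$ on $\PP^N$ with $r<n$, is {\it generic} if the coefficients of the $f_i$ are algebraically independent over $k$. It is smooth and irreducible. We write $k(f_1,\dots,f_r)$ for the field of the coefficients, and use the same terms over other base fields.

An object over $\KK$ which is invariant under $\Aut(\KK/K)$ is defined over a purely inseparable extension of $K$. (Semi)stability is always tested over an algebraically closed field. It does not change when that field is enlarged, since reductions can be spread out and specialised. Restriction to a generic hypersurface of degree $a$ multiplies the degree of a reduction, or of a subsheaf, by $a$. Hence (semi)stability on a generic curve in $Y$ implies (semi)stability on $Y$.

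\begin{lemma}\label{open}
If $E$ is semistable (resp. stable) on the generic curve of degrees $d_1,\dots,d_{n-1}$, then it is so on the curves in a non-empty open subset of the parameter space.
\end{lemma}

\begin{proof}
Embedding $E(V_P)$ in a sum of line bundles shows that the degrees of reductions on the smooth curves of the family are bounded above. So the reductions of positive (resp. non-negative) degree form a scheme of finite type. Its image in the parameter space is constructible and misses the generic point.
\end{proof}

\begin{lemma}\label{glue}
Let $Y\subset\PP^N$ be a smooth variety of dimension at least two over an algebraically closed field $k'\subset\KK$. Let $D_1,D_2\subset Y_\KK$ be hypersurfaces whose equations $f_1,f_2$ are jointly generic over $k'$, and let $K_i$ be the algebraic closure of $k'(f_i)$.

(i) The function field $k'(Y)$ is algebraically closed in $K_1(D_1)$.

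(ii) Let $\tau_i$ be a rational section over $D_i$, defined over $K_i$, of a $k'$-morphism $\mathcal W\to Y$ of varieties. If $\tau_1$ and $\tau_2$ agree along a component of $D_1\cap D_2$, then $\tau_1$ is the restriction of a rational section over $Y$.
\end{lemma}

\begin{proof}
(i) A finite separable subextension defines a connected \'etale cover of an open subset of $Y$. Its restriction to $D_1$ is geometrically irreducible by Bertini's theorem, and it has a rational section. So its degree is one. Next, let $g\in k'(Y)$ become a $p$-th power in $K_1(D_1)$. Then $dg$ vanishes on the tangent space of $D_1$ at the generic point. This is a generic hyperplane in the tangent space of $Y$. Hence $dg=0$, and $g$ is a $p$-th power in $k'(Y)$.

(ii) Let $x\in Y(\KK)$ be a generic point of the component. Then $(x,f_1,f_2)$ is a generic point of the incidence variety, which is a direct sum of two vector bundles over $Y$. So $x$ is generic on $D_i$ over $K_i$, and the fields $K_1(x)$ and $K_2(x)$ are algebraically independent over $k'(x)$. The common value $\tau_1(x)=\tau_2(x)$ is therefore algebraic over $k'(x)\cong k'(Y)$. Now apply (i).
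\end{proof}

\bigskip
\centerline{\bf The centre of a set of reductions}
\medskip

Let $Y\subset X_\KK$ be a smooth subvariety and let $\mathcal F$ be a field containing $\KK(Y)$. We denote by $\BB(\mathcal F)$ the vectorial Tits building of the $\mathcal F$-group $\Aut(E_{\mathcal F})$; see \cite{Co}. A point $\lambda$ of it consists of a dominant real cocharacter $\bar\lambda$ and an $\mathcal F$-point of $E_{\mathcal F}/Q$, where $Q$ is the standard parabolic attached to $\bar\lambda$. For any $G$-module $V$, it defines a weight filtration $V^{\ge t}(\lambda)$ of $E(V)_{\mathcal F}$.

The building is a complete CAT(0) space, and field extensions induce isometric embeddings. Any two points lie in an apartment, which is a Euclidean vector space. This defines $|\lambda|$ and $\langle\lambda,\varphi\rangle$. The function
$$\varphi\mapsto\langle\lambda,\varphi\rangle=\tfrac12\big(|\lambda|^2+|\varphi|^2-{\rm dist}(\lambda,\varphi)^2\big)$$
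is concave by the CAT(0) inequality.

A point $\lambda\in\BB(\KK(Y))$ gives a reduction to $Q$ on $Y$, and $\bar\lambda$ is a real character of $Q$. Let $\deg\lambda$ be the degree of the associated real line bundle. It is a non-negative combination of the degrees of the induced reductions to the maximal parabolics containing $Q$. Conversely, a reduction $\sigma$ to $P$ and the weight of $\det\mathfrak u_P$ define a point $\varphi_\sigma$ with $\deg\varphi_\sigma=\deg\sigma$. In a common apartment one sees that
\begin{equation}\label{weight}
\ell_\sigma\subset V_P^{\ge1}(\lambda)\iff\langle\lambda,\varphi_\sigma\rangle\ge1 .
\end{equation}

\begin{lemma}\label{centre}
Let $\mathcal P$ be a non-empty set of reductions to $P$ on $Y$, all of degree $\delta>0$. Let $W\subset E(V_P)_{\KK(Y)}$ be the span of the $\ell_\sigma$, $\sigma\in\mathcal P$. Then there is $\lambda\in\BB(\KK(Y))$ with $\deg\lambda>0$ and with the following property. For every extension $\mathcal F$ of $\KK(Y)$, it is the unique shortest point of $\BB(\mathcal F)$ satisfying $W\subset V_P^{\ge1}(\lambda)$.
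\end{lemma}

\begin{proof}
We first show that $\deg$ is concave. For this we may enlarge $\KK$ and replace $Y$ by a generic linear curve section, on which $E$ is generically trivial. On an apartment, $\deg$ is continuous and is linear on each chamber. Let $l$ and $l'$ be the linear forms on two adjacent chambers, separated by the wall of a root $\alpha$ which is positive on the first. The two Borel reductions are distinct sections $s,s'$ of one $\PP^1$-bundle over the curve. Hence
$$l(\alpha)+l'(-\alpha)=-s^2-s'^2=-2\,s\cdot s'\le0 .$$
So $\deg$ is concave across every wall, and therefore concave.

Next, $\deg$ is upper semicontinuous. Indeed, let $\varphi_j\to\varphi$. For large $j$ both points lie in one closed chamber, and there we can write $\varphi_j=(1-\epsilon_j)\varphi+\eta_j$, with $\eta_j$ in that chamber, $\epsilon_j\to0$ and $|\eta_j|\to0$. Since degrees of reductions are bounded above, $\deg\eta_j$ is at most a constant times $|\eta_j|$.

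Thus $\deg\ge\delta$ on the closed convex hull of the $\varphi_\sigma$. Let $\lambda_0$ be the point of this hull nearest to the origin. Then $\lambda_0\ne0$ and $\langle\lambda_0,\varphi_\sigma\rangle\ge|\lambda_0|^2$ for all $\sigma\in\mathcal P$. Put $\lambda=\lambda_0/|\lambda_0|^2$. By (\ref{weight}) we have $W\subset V_P^{\ge1}(\lambda)$. If $\lambda'\in\BB(\mathcal F)$ satisfies the same inclusion, then $\langle\lambda',\lambda_0\rangle\ge1$ by concavity. So $|\lambda'|\ge|\lambda|$, with equality only for $\lambda'=\lambda$.
\end{proof}

\section{Two degeneration arguments}

The first degeneration takes place in a homogeneous bundle over $\PP^N$. Fix degrees $d_1,\dots,d_{n-1}\ge d\ge1$ and put
$$R_i=H^0(\PP^N,\OO(d_i)),\qquad M_i=\ker\big(R_i\otimes\OO\to\OO(d_i)\big),\qquad M=\textstyle\bigoplus_iM_i .$$
Let $q=p^j$, or $q=1$ if $p=0$. A superscript $(q)$ denotes pull-back by $F^j$. Let $\pi:Z_q\to X$ be the total space of $M^{(q)}|_X$, so that ${\rm Pic}\,Z_q={\rm Pic}\,X$. The projection $Z_1\to\prod R_i$ is the universal complete intersection.

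\begin{proposition}\label{syz}
Let $\mathcal K$ be a torsion-free quotient of $\pi^*M_i^{(q)}$ on $Z_q$ with $c_1(\mathcal K)\cdot H^{n-1}<0$. Then its rank $r$ satisfies
$$r\ \ge\ \binom{d+n-1}{n-1}-(n-1).$$
\end{proposition}

\begin{proof}
Write $\det\mathcal K=\pi^*\mathcal L$. For large $e$, the map $\bigwedge^r\pi^*M_i^{(q)}\to\pi^*\mathcal L$ is a non-zero section of $\mathcal L\otimes\mathcal A^{(q)}|_X$, where
$$\mathcal A=\textstyle\bigwedge^rM_i^\vee\otimes\bigoplus_{m\le e}{\rm Sym}^m(M^\vee).$$
The fibre of $\mathcal A$ at $x$ consists of polynomial maps $M_x\to\bigwedge^rM_{i,x}^\vee$, and likewise for $\mathcal A^{(q)}$. In the bundle of lines in $\mathcal A^{(q)}$, let $\mathcal Y$ be the closed subset of maps all of whose values are decomposable. It is projective, and $GL_{N+1}$ acts on it. Let $\xi$ be the class of the relative $\OO(1)$. Our section gives a rational map $X\dashrightarrow\mathcal Y$, and the closure $X'$ of its image satisfies
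$$\xi\cdot H^{n-1}\cdot X'\ \le\ \mathcal L\cdot H^{n-1}\ <\ 0 .$$

Let $B$ be a Borel subgroup of $GL_{N+1}$. By Borel's fixed point theorem, the closure of the $B$-orbit of $X'$ in the Hilbert scheme of $\mathcal Y$ contains a fixed point. So there is a $B$-stable irreducible $X_0\subset\mathcal Y$ of dimension $n$ with $\xi\cdot H^{n-1}\cdot X_0<0$. The image of $X_0$ in $\PP^N$ is $B$-stable, hence linear. If the image had dimension less than $n-1$, the intersection number would be zero. If it had dimension $n-1$, the number would be positive, because $\xi$ is relatively ample. So the image is a linear $\PP^n$.

The group $B$ contains a subgroup $\mathbb G_a^n$ which acts by translations on an open $\mathbb A^n\subset\PP^n$. Let $y\in X_0$ lie over the origin. By dimension, $X_0$ is the closure of the section $z\mapsto z\cdot y$ over $\mathbb A^n$. Since $k$ is perfect, $y=y_1^{(q)}$ for a line $y_1$ in the fibre of $\mathcal A$, again with decomposable values. Therefore this section is the Frobenius pull-back of $z\mapsto z\cdot y_1$. The latter spans a saturated subsheaf $\OO(a)\subset\mathcal A|_{\PP^n}$ with $-qa=\xi\cdot H^{n-1}\cdot X_0$. Thus $a\ge1$, and both $X$ and $q$ have disappeared from the problem.

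Let $s\in\prod R_j$ be general. It cuts out a smooth curve $\Gamma\subset\PP^n$, and $s\in M_x$ for all $x\in\Gamma$. Evaluating the polynomial maps at $s$ gives a non-zero map $\bigwedge^rM_i|_\Gamma\to\OO_\Gamma(-a)$ with decomposable values. It defines a quotient bundle $\mathcal K_0$ of $M_i|_\Gamma$ of rank $r$ whose determinant embeds in $\OO_\Gamma(-1)$. Pushing out the sequence which defines $M_i$, we obtain
$$0\to\mathcal K_0\to\mathcal N\to\OO_\Gamma(d_i)\to0,$$
where $\mathcal N$ is a quotient of $R_i\otimes\OO_\Gamma$.

As $\Gamma$ is a complete intersection, $R_i$ maps onto $H^0(\OO_\Gamma(d_i))$, and hence so does $H^0(\mathcal N)$. As $\mathcal N$ is globally generated of rank $r+1$ on a curve, $r$ general sections span a trivial subbundle. The quotient is $\det\mathcal N$, which embeds in $\OO_\Gamma(d_i-1)$. Therefore
$$h^0(\OO_\Gamma(d_i))\ \le\ h^0(\mathcal N)\ \le\ r+h^0(\OO_\Gamma(d_i-1)).$$
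The function $m\mapsto h^0(\OO_\Gamma(m))-h^0(\OO_\Gamma(m-1))$ is the Hilbert function of a finite complete intersection of degrees $d_1,\dots,d_{n-1}$ in $\PP^{n-1}$. It is non-decreasing, and its value at $d$ is at least $\binom{d+n-1}{n-1}-(n-1)$.
\end{proof}

The second degeneration breaks a hypersurface into several pieces. We keep track of the degree lost where the limits on two pieces disagree.

\begin{proposition}\label{break}
Let $Y$ be a smooth subvariety of $X_{k'}$ of dimension at least two, where $k'\subset\KK$ is algebraically closed. Let $D_1,\dots,D_m$ be jointly generic hypersurfaces in $Y$, with equations $f_i$ of degrees $a_i$. Let $\sigma$ be a reduction to $P$ on a generic hypersurface $\{f=0\}$ in $Y$ of degree $\sum a_i$.

(i) There are reductions $\sigma_i$ to $P$ on $D_i$ with
$$\sum_i\deg\sigma_i\ \ge\ \deg\sigma+\deg\Sigma,$$
where $\Sigma$ is the union of those components of the $D_i\cap D_j$ along which $\sigma_i\ne\sigma_j$.

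(ii) Suppose that the $a_i$ are equal and that $\sigma$ is invariant under $\Aut(\KK/k'(f))$. Then the $\sigma_i$ can be chosen so that every permutation of the pairs $(f_i,\sigma_i)$ is induced by an element of $\Aut(\KK/k')$, and so that $\Sigma$ is either empty or the union of all the $D_i\cap D_j$ with $i\ne j$.
\end{proposition}

\begin{proof}
(i) Let $u$ be a further generic form of degree $\sum a_i$. After enlarging the field we may take $f=f_1\cdots f_m+tu$, with $t$ transcendental over $\KK$. Then $\sigma$ is defined over a finite extension of $\KK(t)$. Choose a discrete valuation ring of this extension above $t=0$, and let $\mathcal D$ be the family $f=0$ over it. By the valuative criterion, $\sigma$ extends to the generic points of the special fibre. This defines the $\sigma_i$.

To prove the inequality we may cut by generic hyperplanes and assume that $\dim Y=2$. The surface $\mathcal D$ is normal, so the closure of the graph of $\sigma$ has connected fibres over $\mathcal D$. As a cycle, its special fibre is $\sum\sigma_i(D_i)$ plus an effective cycle contained in fibres of $E/P$. By connectedness the latter has a component over every point of $\Sigma$. Now take the degree of $\det T_P$, which is constant in the family and positive on curves in the fibres.

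(ii) Here $\sigma$ is defined over a purely inseparable extension of $k'(f)$. So the limit may be formed over the local ring at $t=0$ of $K_0^{1/q}[t^{1/q}]$ for some $q$, where $K_0=k'(f_1,\dots,f_m,u)$. Permutations of the $f_i$ fix $f$, hence they fix $\sigma$ and permute the $\sigma_i$. Moreover the $\sigma_i$ are defined over $K_0^{1/q}$, and each $D_i\cap D_j$ is irreducible over this field. The assertion about $\Sigma$ follows.
\end{proof}

\begin{remark}\label{smooth}
The same argument applies to a family of smooth curves. The degree of a reduction can only rise under specialisation. If it does not rise, then the closure of the graph has no vertical curves, and the reduction extends over the whole family. With the proof of Lemma \ref{open}, it follows that our theorems also hold for general members of the complete linear systems $|d_iH|$.
\end{remark}

\section{Uniform Semistable Restriction Theorem}

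In the next three statements, $C$ is a generic complete intersection curve whose degrees are all at least $d_0$, and $K$ is the field of coefficients of its equations.

\begin{lemma}\label{extend}
(i) Let $\sigma$ be a reduction of $E|_C$, defined over $K$, such that each $U_\beta(\sigma)$ is semistable of negative degree. Then $\sigma$ is the restriction of a reduction on $X$.

(ii) If $p>0$, then for some $j$ the canonical reduction of $F^{j*}E|_C$ has strongly semistable Levi bundle and is the restriction of a reduction of $F^{j*}E$ on $X$.
\end{lemma}

\begin{proof}
(i) Regard $\sigma$ as a rational map $Z_1\dashrightarrow E/P$ over $X$, and suppose that it does not factor through $X$. If $p>0$, the relative Frobenius morphism $Z_1\to Z_q$ identifies $k(Z_q)$ with $k(X)\,k(Z_1)^q$. The intersection of these fields is $k(X)$. So there is a largest $q$ such that $\sigma$ factors through a map $\sigma_q:Z_q\dashrightarrow E/P$. If $p=0$, take $q=1$.

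In both cases the differential of $\sigma_q$ relative to $X$ is non-zero. It is a map $\pi^*M^{(q)}\to\sigma_q^*T_P$, defined outside codimension two. Hence some $\pi^*M_i^{(q)}$ has a non-zero map to some $U_\beta(\sigma_q)$. The image extends to a torsion-free quotient $\mathcal K$ of rank at most $\nu$. Since $Z_1\to Z_q$ is finite and flat, the pull-back of $\mathcal K$ to $C$ is a subsheaf of $U_\beta(\sigma)$. So it has negative degree, that is, $c_1(\mathcal K)\cdot H^{n-1}<0$. By Proposition \ref{syz} and (\ref{d0}), the rank of $\mathcal K$ is at least $\nu+1$. This is a contradiction.

(ii) Take $j$ as in Proposition \ref{known}(ii). By uniqueness, the canonical reduction is defined over a purely inseparable extension of $K$. A Frobenius pull-back raises its coordinates to the $p$-th power, so after increasing $j$ it is defined over $K$. By Proposition \ref{known}(iii) we can apply (i) to $F^{j*}E$.
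\end{proof}

\begin{theorem}\label{good}
Let $C$ be a generic complete intersection curve with all degrees at least $d_0$.

(i) If $p=0$ or $p\ge2h-1$, and $E$ is semistable, then $E|_C$ is semistable.

(ii) If $p>0$ and $E$ is strongly semistable, then $E|_C$ is strongly semistable.

In both cases $E$ is semistable on a general curve of the same degrees.
\end{theorem}

\begin{proof}
(i) Let $(P,\sigma)$ be the canonical reduction of $E|_C$. Let $\rho^\vee$ be half the sum of the positive coroots of $G$, and let $w_L$ be the longest element of the Weyl group of $L$. Then $2\rho_L^\vee=\rho^\vee-w_L\rho^\vee$, so $\langle\omega,2\rho_L^\vee\rangle\le2h-2$ for every root $\omega$. By Proposition \ref{known}(iii), the $U_\beta(\sigma)$ are semistable of negative degree.

In particular $H^0(C,\sigma^*T_P)=0$. So $\sigma$ is an unramified point of the scheme of sections over $K$, and it is defined over a separable extension of $K$. By uniqueness it is defined over $K$. By Lemma \ref{extend}(i) it extends to $X$. If $P\ne G$, the extension destabilises $E$. Hence $P=G$.

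(ii) In the same way, the parabolic in Lemma \ref{extend}(ii) must be $G$.

The last assertion follows from Lemma \ref{open}.
\end{proof}

For the remaining cases we first use Lemma \ref{extend} to bound the instability of the restrictions, independently of $E$. Put $\gamma=bh\kappa$.

\begin{lemma}\label{bound}
Let $p>0$ and let $E$ be semistable. Let $Y$ be a generic complete intersection of positive dimension with all degrees at least $d_0$. Then
$$\mu_{\max}\big(E(V_P)|_Y\big)\le\gamma\deg Y$$
for every $P$. In particular every reduction on $Y$ has degree at most $\gamma\deg Y$.
\end{lemma}

\begin{proof}
By restricting further, we may assume that $Y=C$. Take the reduction of $F^{j*}E$ on $X$ given by Lemma \ref{extend}(ii), and let $\mu$ be its type on $C$. We estimate $\mu$ by the canonical connection, as in \cite{La2}.

Let $\alpha$ be a simple root with $\langle\alpha,\mu\rangle>0$, and let $\tau$ be the induced reduction to the corresponding maximal parabolic $Q$. Then $\tau^*T_Q|_C$ is filtered by semistable bundles of slopes at most $-\langle\alpha,\mu\rangle$. In particular $\deg\tau>0$. Let $i\le j$ be the largest integer such that $\tau=F^{i*}\tau'$ for a reduction $\tau'$ of $F^{(j-i)*}E$ on $X$. Since $E$ is semistable, $i<j$. By Cartier descent, the second fundamental form $T_X\to\tau'^*T_Q$ of the canonical connection is non-zero. Its image has slope at least $-\kappa H^n$. Restricting the image to $C$ and pulling it back by $F^i$, we get
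$$\langle\alpha,\mu\rangle\le p^i\kappa\deg C\le p^j\kappa\deg C .$$

The bundle $F^{j*}E(V_P)|_C$ is filtered by semistable bundles of slopes $\langle\omega,\mu\rangle$, where $\omega$ runs over the weights of $V_P$. Each $\omega$ is a sum of distinct roots. There are $b$ positive roots, and each has height less than $h$. So these slopes are at most $p^j\gamma\deg C$, and the lemma follows.
\end{proof}

\begin{theorem}\label{ss}
Let $p$ be arbitrary, and put
$$d_*=(2w+3)\big(d_0+\lfloor wbh\kappa\rfloor\big)+w(w+1).$$
Every semistable $G$-bundle on $X$ is semistable on the generic, and hence on a general, complete intersection curve whose degrees are all at least $d_*$.
\end{theorem}

\begin{proof}
By Theorem \ref{good} we may assume that $p>0$. We cut by one hypersurface at a time. Let $Y$ be $X$ itself, or a generic complete intersection of dimension at least two with degrees at least $d_*$. Let $k'$ be the algebraic closure of its field of coefficients. Assuming that $E|_Y$ is semistable, we show that $E$ is semistable on a generic hypersurface in $Y$ of any degree $\ge d_*$.

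\medskip
\noindent{\it Claim.} If $m\ge w+1$ and $a\ge d_0+\lfloor w\gamma\rfloor$, then $E$ is semistable on a generic hypersurface $\{f=0\}$ in $Y$ of degree $ma$.
\medskip

Every integer $\ge d_*$ has the form $(w+1)a+(w+2)a'$ with $a,a'\ge d_0+\lfloor w\gamma\rfloor$. So the theorem follows from the claim and Proposition \ref{break}(i), applied with two components.

Suppose that the claim fails. Take a destabilising reduction and apply Lemma \ref{centre} to the set of its conjugates under $\Aut(\KK/k'(f))$. The resulting point of the building is invariant and has positive degree. So there is an invariant reduction $\sigma$ of positive degree to some maximal parabolic $P$.

Proposition \ref{break}(ii) gives reductions $\sigma_1,\dots,\sigma_m$ on hypersurfaces $D_1,\dots,D_m$ of degree $a$. They have a common degree $\delta>0$, and $\delta\le\gamma a\deg Y$ by Lemma \ref{bound}. If $\Sigma$ were non-empty, we would have $m\delta\ge\binom m2a^2\deg Y$. This is impossible since $m\ge3$ and $a>\gamma$. Hence $\sigma_i=\sigma_j$ along $D_i\cap D_j$ for all $i,j$.

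For $S\subset\{1,\dots,m\}$ let $k_S$ be the algebraic closure of $k'(f_j:j\in S)$. For $i\in S$ let
$$W_{S,i}\subset E(V_P)_{\KK(D_i)}$$
be the span of the lines $\ell_{g\sigma_i}$ with $g\in\Aut(\KK/k_S)$. It is defined over $k_S(D_i)$, and it shrinks as $S$ grows. By symmetry its dimension depends only on $|S|$. This dimension lies between $1$ and $w$, and $m>w$. So it takes the same value $r$ for two consecutive values of $|S|$. Thus there is $I\subset\{3,\dots,m\}$ such that, with $S=I\cup\{1,2\}$,
$$W_i:=W_{I\cup\{i\},i}=W_{S,i}\qquad(i=1,2).$$

Choose $g_1,\dots,g_r\in\Aut(\KK/k_S)$ such that the lines $\ell_{g_l\sigma_1}$ span $W_1$. Regard $W_i$ as a saturated subsheaf of $E(V_P)|_{D_i}$. By Lemma \ref{bound}, the map $\bigoplus_l\ell_{g_l\sigma_1}\to W_1$ degenerates along a divisor of degree at most
$$r\gamma a\deg Y\ <\ a^2\deg Y=\deg(D_1\cap D_2).$$
So it is an isomorphism at the generic point of some component of $D_1\cap D_2$. At that point $g_l\sigma_1=g_l\sigma_2$ for all $l$. Hence the fibre of $W_1$ there is contained in that of $W_2$, and the two fibres are equal. Apply Lemma \ref{glue}(ii) over $k_I$ to the Grassmann bundle of $E(V_P)$. It shows that $W_1$ is defined over $k_I(Y)$.

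Finally, apply Lemma \ref{centre} on $D_1$ to the conjugates of $\sigma_1$ over $k_{I\cup\{1\}}$. We get a point $\lambda$ of positive degree which is determined by $W_1$. It is invariant under $\Aut(\KK/k_{I\cup\{1\}})$, so it lies in $\BB(\mathcal F)$ for $\mathcal F=k_{I\cup\{1\}}(D_1)$. Its characterisation remains valid over the algebraic closure $\bar{\mathcal F}$. So it is invariant under $\Aut(\bar{\mathcal F}/k_I(Y))$, and its underlying reduction is algebraic over $k_I(Y)$. By Lemma \ref{glue}(i), this reduction is defined over $k_I(Y)$. We obtain a point of $\BB(k_I(Y))$, defined in the same way, whose degree on $Y$ is $(\deg\lambda)/a>0$. This contradicts the semistability of $E|_Y$ and proves the claim.
\end{proof}

\section{Uniform Stable Restriction Theorem}

In this section $e\ge1$ is an integer such that $E$ is semistable on every generic complete intersection curve with all degrees at least $e$. We first show that reductions of degree zero have few parameters.

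\begin{lemma}\label{rigid}
Let $D$ be a generic complete intersection with all degrees at least $e$, and let $Z\subset D$ be a prime divisor. Suppose that the equations of $D$, and $Z$, are defined over an algebraically closed field $K\subset\KK$. Let $\sigma$ be a reduction of degree zero on $D$, with field of definition $K_\sigma\supset K$. Then $K_\sigma$ has transcendence degree at most $b$ over $K$. If $\sigma|_Z$ is defined over $K$, then so is $\sigma$.
\end{lemma}

\begin{proof}
First let $C$ be any smooth curve on which $E$ is semistable. The reductions to $P$ of degree zero on $C$ form a scheme $\mathcal R$ of finite type, which is proper by Remark \ref{smooth}. Evaluation at any point $x\in C$ is a finite map on $\mathcal R$. Indeed, suppose that it contracts a complete curve $\Gamma\subset\mathcal R$. Then $\det T_P$ has degree zero on $\Gamma\times\{x\}$, hence on every $\Gamma\times\{y\}$. So all the evaluations contract $\Gamma$, which is absurd.

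Now let $x$ be a generic point of $Z$ over $K_\sigma$, and let $y$ be a generic point of $D$ over $K_\sigma(x)$. Cut $D$ down to a curve $C$ by forms of degree $e$ which are generic over $K_\sigma(x,y)$ among those vanishing at $x$ and $y$. If $\dim D=1$, take $C=D$. The variety of triples $(x,y,C)$ with $x\ne y$ is irreducible, and it dominates the space of curves because every such curve meets $Z$. So $C$ is generic in $D$ over $K_\sigma$. Thus $E|_C$ is semistable and $\sigma|_C$ has degree zero.

By the first paragraph, $\sigma(y)$ is algebraic over the field generated by $K(x,\sigma(x),y)$ and the coefficients of $C$. These coefficients are independent of $K_\sigma(x,y)$ over $K(x,y)$. So $\sigma(y)$ is algebraic over $K(x,\sigma(x),y)$. The graph of $\sigma$ is then a component of the locus of $(y,\sigma(y))$ over $K(x,\sigma(x))$. Hence the elements of $K_\sigma$ are algebraic over $K(x,\sigma(x))$. Since $x$ is independent of $K_\sigma$ over $K$, and $\dim G/P\le b$, both assertions follow.
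\end{proof}

\begin{theorem}\label{st}
Let $E$ be a stable $G$-bundle on $X$. Then $E$ is stable on the generic, and hence on a general, complete intersection curve whose degrees are all at least $(2b+3)d_*$. If $p=0$, or $p\ge2h-1$, or $E$ is strongly semistable, then degrees at least $(2b+3)d_0$ suffice.
\end{theorem}

\begin{proof}
By Theorems \ref{ss} and \ref{good} we may take $e=d_*$ and $e=d_0$ respectively. Again we cut by one hypersurface at a time. Let $Y$ be $X$, or a generic complete intersection of dimension at least two with degrees at least $e$, defined over an algebraically closed field $k'$. Assume that $E|_Y$ is stable. Suppose that a generic hypersurface in $Y$ of degree at least $(2b+3)e$ carries a reduction of non-negative degree to a maximal parabolic.

Apply Proposition \ref{break}(i) with hypersurfaces $D_0,\dots,D_{2b+2}$, all of degree at least $e$. Each $E|_{D_i}$ is semistable. So every $\sigma_i$ has degree zero, and $\sigma_i=\sigma_j$ along $D_i\cap D_j$ for all $i,j$.

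Let $k''$ be the algebraic closure of the field of definition of $\sigma_0$ over $k'(f_0)$. By Lemma \ref{rigid} its transcendence degree over $k'(f_0)$ is at most $b$. The $b+1$ pairs $(f_1,f_2),\dots,(f_{2b+1},f_{2b+2})$ are jointly generic over $k'(f_0)$. Hence at least one of them, say $(f_1,f_2)$, is still generic over $k''$.

For $i=1,2$ the reduction $\sigma_i$ agrees with $\sigma_0$ along $D_0\cap D_i$. By the second assertion of Lemma \ref{rigid}, it is defined over the algebraic closure of $k''(f_i)$. Since $\sigma_1=\sigma_2$ along $D_1\cap D_2$, Lemma \ref{glue}(ii) shows that $\sigma_1$ is the restriction of a reduction on $Y_{k''}$. That reduction has degree zero, which contradicts the stability of $E|_Y$. The assertion about general curves follows from Lemma \ref{open}.
\end{proof}

\begin{remark}
Since $d_0\le\nu+1$, we have $(2b+3)d_*\le c(G)(1+\kappa)$ with $c(G)$ depending only on the root system. This is the bound stated in the introduction. The same bounds hold for generic complete intersections of any positive dimension, because these contain generic curves. Finally, Theorem \ref{st} can be applied to all Frobenius pull-backs at once. So a strongly stable bundle is strongly stable on the generic curve with degrees at least $(2b+3)d_0$.
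\end{remark}

\section{Sharpness of the bounds}

We now show that the linear growth in $\kappa$ in Theorems \ref{ss} and \ref{st} cannot be improved.

\begin{proposition}\label{ex}
Let $p=2$. Let $\Gamma$ be a smooth plane curve of degree $m\ge4$, and let $X=\Gamma\times\Gamma$ with $H=\OO(1)\boxtimes\OO(1)$. Then $\kappa=(m-3)/2$. There is a stable $SO_8$-bundle on $X$ which is not semistable on any smooth curve $C\in|dH|$ with $1\le d<2\kappa$.
\end{proposition}

\begin{proof}
We have $H^2=2m^2$ and $K_X=(m-3)H$. The bundle $\Omega_X$ is a sum of two line bundles of degree $(m-3)m^2$. This gives the value of $\kappa$.

Let $A=F_*\OO_X$, a vector bundle of rank four. We claim that $\mu_{\min}(A)>0$. The kernel $J$ of $F^*A\to\OO_X$ satisfies $J/J^2=\Omega_X$ and $J^2=K_X$, so $\mu_{\min}(J)>0$. Let $A/A'$ be a non-zero torsion-free quotient of degree $\le0$. The image of $J$ in $F^*(A/A')$ has positive degree unless it is zero, and its cokernel is a quotient of $\OO_X$. So the image is zero and $J=F^*A'$. But the canonical connection does not preserve $J$, since it induces an isomorphism $J/J^2\to\Omega_X$. This proves the claim.

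A local section $f$ of $A$ is a function on $X$, and $a\in\OO_X$ acts on it by $f\mapsto a^2f$. Hence
$$Q(f,\lambda)=f+\lambda(f)$$
is an $\OO_X$-valued quadratic form on $A\oplus A^\vee$. Its polar form is the duality pairing, so it is non-degenerate. The subbundle $A^\vee$ is totally singular of rank four, so we obtain an $SO_8$-bundle $E$. Reductions to maximal parabolics are given by non-zero totally singular subsheaves, and the degree of a reduction is a positive multiple of the degree of the subsheaf. A totally singular subsheaf meets $A$ in zero. So it embeds in $A^\vee$ and has negative degree. Thus $E$ is stable.

On a smooth curve $C\in|dH|$ of genus $g$ we have $A|_C=F_*\big(\OO_X/\OO_X(-2C)\big)$, and $Q$ restricts to reduction modulo $\OO_X(-C)$. So the rank two subbundle $F_*\big(\OO_C(-C)\big)$ is totally singular. As $F_*$ preserves Euler characteristics, its degree is
$$g-1-C^2=\tfrac12(K_X\cdot C-C^2)=d(m-3-d)m^2 .$$
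This is positive for $d<m-3=2\kappa$.
\end{proof}

\begin{remark}\label{rank}
The degrees must also grow with $G$, in every characteristic. Let $\Pi\subset\PP^n$ be a hyperplane and let $d\ge2$. Let $R\subset H^0(\OO_\Pi(d))$ be a general subspace of codimension $n-2$. It has no base points, and its dimension is $r=\binom{d+n-1}{n-1}-n+2$. The kernel $E$ of $R\otimes\OO_{\PP^n}\to\OO_\Pi(d)$ is a vector bundle of rank $r$ and degree $-1$ without sections. A reflexive subsheaf of degree zero of a trivial bundle is trivial, so every non-zero subsheaf of $E$ has degree at most $-1$. Hence $E$ is stable.

Let $C$ be a general complete intersection of $n-1$ forms of degree $d$. Some non-zero combination of their restrictions to $\Pi$ lies in $R$, and it gives a section of $E|_C$. So $E|_C$ is not semistable.

Thus for $GL_r$, the number $\nu=\lfloor r^2/4\rfloor$ in (\ref{d0}) cannot in general be replaced by anything smaller than $r-1$. In particular the value $d_0=3$ for $GL_3$ on surfaces is optimal. We do not decide whether $\nu$ can be replaced by the semisimple rank for every $G$. Nor do we classify the pairs $(G,p)$ with $p<2h-1$ for which the term $\kappa$ is needed.
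\end{remark}

\end{document}
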